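\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{openproblem}{Open Problem}
\newcommand{\NP}{{\sf NP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}

\title{On the Complexity of Independent Transversals:\\ Dichotomies for Feedback Vertex Set,\\ Odd Cycle Transversal and Beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The problems {\sc Independent Feedback Vertex Set} and {\sc Independent Odd Cycle Transversal} ask for a smallest independent set that meets every cycle or every odd cycle, respectively, of a graph. Both are \NP-hard for $H$-free graphs unless $H$ is a linear forest. We prove that both are polynomial-time solvable, even with weights, for every linear forest $H$, which completes the two classifications.

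Our algorithms work whenever we forbid one forest of paths and subdivided claws and one line graph of such a forest. For these classes we prove a meta-theorem: for every $\mathsf{CMSO}_2$-definable class $\cX$ that excludes a complete bipartite subgraph, a minimum-weight independent set whose deletion leaves a graph in $\cX$ can be found in polynomial time. Unless ${\sf P}=\NP$, this holds for no other class defined by finitely many forbidden induced subgraphs. The same method gives polynomial-time algorithms for all loopless targets on the tractable side of the list homomorphism dichotomies of Okrasa and Rz\k{a}\.zewski.
\end{abstract}

\section{Introduction}\label{s-intro}

Many graph problems ask for a small set of vertices whose deletion destroys every substructure of a given kind. For a graph class $\cX$, an {\em $\cX$-transversal} of a graph $G$ is a set $S\subseteq V(G)$ with $G-S\in\cX$. When $\cX$ consists of the edgeless graphs, the forests or the bipartite graphs, we obtain the {\em vertex covers}, {\em feedback vertex sets} and {\em odd cycle transversals}, respectively. We consider transversals that are also {\em independent}, that is, contain no two adjacent vertices.

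Dabrowski, Johnson, Paesani, Paulusma and Zamaraev~\cite{DJPPZ} studied how much this requirement can increase the minimum size of a transversal in an $H$-free graph. One purpose of their study was to see whether bounds on this {\em price of independence} lead to algorithms. They found that the price is unbounded for most graphs $H$, so algorithms for the independent problems are unlikely to come from algorithms for the classical ones. This leaves the following question:
\begin{quote}
{\em For which forbidden induced subgraphs can a minimum independent transversal be found in polynomial time?}
\end{quote}

For vertex cover the independent problem is easy for all graphs. Bonamy et al.~\cite{BDFJP} showed that {\sc Independent Feedback Vertex Set} and {\sc Independent Odd Cycle Transversal} are \NP-hard for $H$-free graphs unless $H$ is a {\em linear forest}, that is, a disjoint union of paths. They also solved both problems for $P_5$-free graphs. The classical {\sc Feedback Vertex Set} problem is polynomial-time solvable for $P_6$-free graphs~\cite{CMPPR} and for $P_7$-free graphs of bounded clique number~\cite{CCKPR}, whereas {\sc Odd Cycle Transversal} is \NP-hard for $P_6$-free graphs~\cite{DFJPPR}. Merely deciding whether an independent odd cycle transversal exists is the {\sc 3-Colouring} problem. For this, the literature provides a polynomial-time algorithm for $P_7$-free graphs~\cite{BCMSSZ} and a quasi-polynomial-time algorithm for $P_t$-free graphs~\cite{PPR}, which builds on~\cite{GL}; see~\cite{R26} for a recent account.

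We need two graph classes to present our results. Let $S_t$ be the tree obtained from the claw $K_{1,3}$ by subdividing each edge $t-1$ times, and let $T_t$ be its line graph. We write $tH$ for the disjoint union of $t$ copies of $H$. Let $\cS$ and $\cT$ consist of the graphs that are induced subgraphs of $tS_t$ and $tT_t$, respectively, for some $t$. Every linear forest lies in both $\cS$ and $\cT$. In the {\em weighted} version of a transversal problem, vertices have rational weights, and we must find a solution of minimum weight or report that there is none.

\subparagraph*{One Forbidden Induced Subgraph}
Our first result answers the question for $H$-free graphs.

\begin{theorem}\label{t-H}
Let $H$ be a graph. If $H$ is a linear forest, then the weighted versions of {\sc Independent Feedback Vertex Set} and {\sc Independent Odd Cycle Transversal} are polynomial-time solvable for $H$-free graphs. Otherwise both problems are \NP-hard for $H$-free graphs.
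\end{theorem}

The hardness is from~\cite{BDFJP}. The algorithms are special cases of the next two theorems.

\subparagraph*{Feedback Vertex Set and Other Sparse Transversals}
A class $\cX$ is {\em sparse} if, for some $s$, no graph in $\cX$ contains $K_{s,s}$ as a (not necessarily induced) subgraph. It is {\em definable} if it is defined by a sentence of counting monadic second-order logic with edge-set quantification ($\mathsf{CMSO}_2$). Examples of sparse definable classes are the forests, the graphs without even cycles, the $d$-degenerate graphs and every proper minor-closed class. In Section~\ref{s-fvs} we determine exactly when all the corresponding problems are tractable.

\begin{theorem}\label{t-sparse}
Let $\cF$ be a finite set of graphs. If $\cF$ contains a graph from $\cS$ and a graph from $\cT$, then for every sparse definable class $\cX$, weighted {\sc Independent $\cX$-Transversal} is polynomial-time solvable for $\cF$-free graphs. Otherwise the problem is \NP-hard for $\cF$-free graphs when $\cX$ is the class of planar graphs, even without weights.
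\end{theorem}

Lozin and Razgon~\cite{LR} proved that, for finite $\cF$, the $\cF$-free graphs have bounded treewidth if and only if $\cF$ contains a complete graph, a complete bipartite graph, a graph from $\cS$ and a graph from $\cT$. Theorem~\ref{t-sparse} shows that only the last two conditions matter for our problems.

\subparagraph*{Odd Cycle Transversal and Homomorphisms}
The bipartite graphs do not form a sparse class. We deal with them in Section~\ref{s-oct}.

\begin{theorem}\label{t-oct}
Let $\cF$ be a finite set of graphs that contains a graph from $\cT$. If $\cF$ also contains a graph from $\cS$, then weighted {\sc Independent Odd Cycle Transversal} is polynomial-time solvable for $\cF$-free graphs. Otherwise the problem is \NP-hard for $\cF$-free graphs, even without weights.
\end{theorem}

For a fixed graph $J$, an instance of {\sc List $J$-Colouring} is a graph $G$ with a list $L(v)\subseteq V(J)$ of {\em colours} for each vertex $v$. A solution gives every vertex a colour from its list so that adjacent vertices receive colours that are adjacent in $J$. In {\sc Weighted $J$-Colouring}, every vertex has a cost for each colour, every edge has a cost for each pair of colours at its ends, and we seek a solution of minimum total cost.

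\begin{theorem}\label{t-hom}
Let $J$ be a graph without loops, and let $\cF$ contain a graph from $\cS$. Suppose that $J$ is triangle-free or that $\cF$ contains a graph from $\cT$. Then the following problems are polynomial-time solvable for $\cF$-free graphs:
\begin{itemize}
\item[(i)] {\sc Weighted $J$-Colouring}, if no two vertices of $J$ have two common neighbours;
\item[(ii)] {\sc List $J$-Colouring}, if $J$ is non-predacious.
\end{itemize}
\end{theorem}

We recall the meaning of ``non-predacious'' in Section~\ref{s-oct}. Okrasa and Rz\k{a}\.zewski~\cite{OR20,OR21} showed that for every other $J$ the respective problem is hard for $P_t$-free graphs, for some $t$. For non-predacious $J$, their algorithms take time $n^{O(\log^2 n)}$ for $P_t$-free graphs and, if $J$ is also loopless and triangle-free, time $2^{O(\sqrt{n\log n})}$ for $S_t$-free graphs~\cite{OR21}.

\subparagraph*{Our Method}
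In each of our problems, every solution is almost constant on one side of every complete bipartite subgraph. From this we obtain separators on which an optimal solution can be guessed in polynomially many ways. The difficulty is that guesses accumulate during the recursion. We forget old guesses even when this makes the current subproblem larger. We measure progress instead by an auxiliary region, whose boundary is never guessed.

Several ingredients have precedents. Treating dense parts separately from sparse ones underlies~\cite{GL,PPR}. For graphs with no large induced complete bipartite subgraph, Hajebi and Spirkl~\cite{HS} and Chudnovsky and Rz\k{a}\.zewski~\cite{CR} use hitting and separation lemmas of the same kind as Lemmas~\ref{l-hit} and~\ref{l-split}. The latter paper also uses the fact that once two sets are separated, every component avoids the neighbourhood of one of them. Keeping a boundary small by separating it in a balanced way goes back to Robertson and Seymour~\cite{RS}; our version is close to that of Marx~\cite{Ma}. Repeatedly improving a table under a lexicographic order, without knowing the decomposition, is an idea of Abrishami et al.~\cite{ACPRS}.

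\subparagraph*{Further Notation}
A graph is {\em $\cF$-free} if none of its induced subgraphs is isomorphic to a member of $\cF$. We write $N(v)$ for the set of neighbours of $v$, and $N[X]$ for the set $X$ together with all neighbours of its vertices. Two vertex sets {\em touch} if they intersect or are joined by an edge; otherwise they are {\em anti-complete}. We identify paths and components with their vertex sets. Unless stated otherwise, a {\em measure} is a probability measure on a finite set.

We use the minimax theorem for finite zero-sum games and three facts about a set system of VC-dimension at most $d$ (see~\cite[Chapter~10]{Mat}).
\begin{itemize}
\item It has at most $(k+1)^d$ traces on any $k$ points (the Sauer--Shelah lemma).
\item Its dual system has VC-dimension less than $2^{d+1}$.
\item For every measure and every $\varepsilon>0$ there is an {\em $\varepsilon$-net}: a subset of the support, of size bounded in terms of $d$ and $\varepsilon$, that meets every member of measure at least $\varepsilon$.
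\end{itemize}

\section{A Decomposition Theorem}\label{s-dec}

In this section we prove the structural result behind all our algorithms. Fix integers $q,s,t\geq2$. Let $G$ be a connected $q$-colourable $(tS_t,tT_t)$-free graph on $n$ vertices. Suppose that some subsets of $V(G)$ are declared {\em pure}, in such a way that:
\begin{itemize}
\item[(P1)] every singleton is pure;
\item[(P2)] every set that is not pure contains between $1$ and $s$ vertices whose common neighbourhood is pure.
\end{itemize}
Later, the pure sets will be those on which an optimal solution is easy to describe. A {\em constant} depends only on $q,s,t$ and the other parameters named, and never on $G$ or on the pure sets.

An {\em $m$-cell} is a singleton or a set $\{v\in V(G) : N(v)\cap X=Y\}$ with $Y\subseteq X\subseteq V(G)$ and $|X|\leq m$. A set is {\em $m$-simple} if it is a union of at most $m$ pure $m$-cells. A measure on vertices is {\em $\varepsilon$-dense} if two independent samples from it are equal or adjacent with probability at least $\varepsilon$. We begin with three lemmas about neighbourhoods and cells.

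\begin{lemma}\label{l-vc}
The set system $\{N(v) : v\in V(G)\}$ has VC-dimension at most a constant $d$.
\end{lemma}

\begin{proof}
Let $F=tS_t$, with bipartition $(F_1,F_2)$, and fix a $q$-colouring of $G$. Suppose that a very large set is shattered. Then so is a large independent set $X$, and the neighbourhoods of the vertices in some colour class $I$ have at least $2^{|X|}/q$ traces on $X$. By the Sauer--Shelah lemma they shatter a subset of $X$ of size $|V(F)|$, which we identify with $V(F)$. For each $u\in F_2$, choose a vertex of $I$ whose trace on $V(F)$ is $N_F(u)\cup\{u\}$. The chosen vertices are distinct, and they lie outside $X$ because they have neighbours in $X$. Together with $F_1$ they induce $F$, a contradiction.
\end{proof}

\begin{lemma}\label{l-cluster}
For every $\varepsilon>0$ there is a constant $m$ such that the following statements hold.
\begin{itemize}
\item[(i)] Let $\nu$ and $\beta$ be measures with $\nu(N(v))\geq\varepsilon$ for all $v$ in the support of $\beta$. Then there is an $m$-cell $W$ with $\beta(W)\geq1/m$ in which any $s$ or fewer vertices have a common neighbourhood of $\nu$-measure at least $\varepsilon/2$.
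\item[(ii)] Let $\nu$ be $\varepsilon$-dense, with $\nu(v)<\varepsilon/2$ for every vertex $v$. Then there is an $m$-cell $W$ with $\nu(W)\geq1/m$ in which any $s$ or fewer vertices have a common neighbourhood of $\nu$-measure at least $\varepsilon/8$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sets $N(u)\setminus N(v)$ have at most $(k+1)^{2d}$ traces on any $k$ vertices, so their VC-dimension is bounded. Let $X$ be an $\varepsilon/(2s)$-net for them with respect to $\nu$. Partition the vertices according to their neighbourhoods in $X$, and let $W$ be a class of largest $\beta$-measure. Choose $u\in W$ in the support of $\beta$. For every $v\in W$, the set $N(u)\setminus N(v)$ misses $X$, so its $\nu$-measure is less than $\varepsilon/(2s)$. The statement follows.

(ii) Two samples are adjacent with probability at least $\varepsilon/2$. Hence the vertices $v$ with $\nu(N(v))\geq\varepsilon/4$ have total measure at least $\varepsilon/4$. Let $\beta$ be $\nu$ conditioned on these vertices, apply~(i) with $\varepsilon/4$, and increase $m$.
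\end{proof}

\begin{lemma}\label{l-round}
For all $\ell,m$ and $\delta>0$ there is a constant $c$ with the following property. Let $\cQ$ be a family of vertex sets of size at most $\ell$, and let $\cC$ be a family of $m$-cells. Suppose that
\begin{itemize}
\item[(i)] under some measure on $\cC$, every set in $\cQ$ is met with probability at least $\delta$; or
\item[(ii)] for every measure on $\cQ$, some cell in $\cC$ is met with probability at least $\delta$.
\end{itemize}
Then the union of some at most $c$ cells of $\cC$ meets every set in $\cQ$.
\end{lemma}

\begin{proof}
By the minimax theorem, (ii) implies~(i). The trace of an $m$-cell on a set is either of size at most one or a Boolean combination of the traces of at most $m$ neighbourhoods. So, by Lemma~\ref{l-vc}, the number of traces of $\cC$ on the union of $k$ members of $\cQ$ is bounded by a fixed polynomial in $k$. Thus the sets $\{Q\in\cQ : Q\cap C\neq\emptyset\}$, for $C\in\cC$, form a system of bounded VC-dimension. So do the dual sets $\{C\in\cC : Q\cap C\neq\emptyset\}$, for $Q\in\cQ$. We take a $\delta$-net for the latter.
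\end{proof}

Let $U\subseteq V(G)$. A {\em cell system on $U$} is a sequence $\cC_2\subseteq\cC_3\subseteq\cdots$, where $\cC_m$ is a family of $m$-cells, with the following property: for every $\varepsilon>0$ there is a constant $m=m(\varepsilon)$ such that every $\varepsilon$-dense measure on $U$ gives measure at least $1/m$ to some cell of $\cC_m$. Constants in statements about a cell system may depend on the function $m(\cdot)$. We use two cell systems, and for both this function depends only on $q,s,t$. Here is the first.

\begin{lemma}\label{l-pure}
The families of pure $m$-cells form a cell system on every $U\subseteq V(G)$.
\end{lemma}

\begin{proof}
Let $\nu$ be $\varepsilon$-dense. If some vertex has measure at least $\varepsilon/2$, then we use~(P1). Otherwise take $W$ from Lemma~\ref{l-cluster}(ii). Either $W$ is pure, or (P2) gives a pure $s$-cell of measure at least $\varepsilon/8$.
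\end{proof}

For a measure $\lambda$ on $U$ and $\theta>0$, let $B_\theta(\lambda)=\{v\in U : \lambda(N(v))>\theta\}$.

\begin{lemma}\label{l-hit}
Let $(\cC_m)$ be a cell system on $U$. For all $k,\ell$ and $\theta>0$ there is a constant $c$ such that the following statements hold.
\begin{itemize}
\item[(i)] Let $\cQ$ be a family of non-empty subsets of $U$ of size at most $\ell$, no $k$ of which are pairwise anti-complete. Then the union of some at most $c$ cells of $\cC_c$ meets every set in $\cQ$.
\item[(ii)] For every measure $\lambda$ on $U$, either some cell of $\cC_c$ has $\lambda$-measure at least $1/c$, or $B_\theta(\lambda)$ is covered by at most $c$ cells of $\cC_c$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take any measure on $\cQ$. Among $k$ samples some two touch, so two samples touch with probability at least $1/k^2$. A uniformly random vertex of a random member therefore has a $(k\ell)^{-2}$-dense distribution. Hence, for a constant $m$, some cell of $\cC_m$ meets a random member with probability at least $1/m$. Apply Lemma~\ref{l-round}.

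(ii) Let $m=m(\theta/2)$, and suppose that $\lambda(C)<1/m$ for all $C\in\cC_m$. For every measure $\beta$ on $B_\theta(\lambda)$, the measure $(\beta+\lambda)/2$ is $(\theta/2)$-dense, so $\beta(C)\geq1/m$ for some $C\in\cC_m$. Apply Lemma~\ref{l-round} to the singletons of $B_\theta(\lambda)$.
\end{proof}

The graph $G$ has no $t$ pairwise anti-complete induced copies of $S_t$, and the same holds for $T_t$. By Lemmas~\ref{l-pure} and~\ref{l-hit}(i), for a constant $c_0$ there is a $c_0$-simple set $M_0$ such that
$$G'=G-M_0$$
is $(S_t,T_t)$-free. From now on, $U=V(G')$.

A {\em tail} of a connected vertex set $A$ is an induced path on $t+1$ vertices outside $A$ whose first vertex has a neighbour in $A$ and whose other vertices do not. The next lemma is folklore.

\begin{lemma}\label{l-tails}
In an $(S_t,T_t)$-free graph, no connected set has three pairwise anti-complete tails.
\end{lemma}

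\begin{proof}
Suppose that $A$ has such tails $R_1,R_2,R_3$, with first vertices $a_1,a_2,a_3$. Let $Q$ be an induced path from $a_1$ to $a_2$ with interior in $A$. Let $Q'$ be a shortest path in $A\cup\{a_3\}$ from $a_3$ to a vertex $z$ that has a neighbour on $Q$. Then $R_1\cup Q\cup R_2$ and $R_3\cup Q'$ are disjoint induced paths, and every edge between them joins $z$ to $Q$. Let $p$ and $p'$ be the first and last neighbours of $z$ on $Q$. If $p=p'$, then we find an induced $S_t$ centred at $p$. If $p$ and $p'$ are adjacent, then we find an induced $T_t$ with triangle $zpp'$. Otherwise we find an induced $S_t$ centred at $z$.
\end{proof}

We now show that every cell system provides balanced separators.

\begin{lemma}\label{l-sep}
There is a number $\theta>0$, depending only on $t$, such that for every cell system $(\cC_m)$ on $U$ there is a constant $c$ with the following property. Let $\lambda$ be a measure on an independent set $X\subseteq U$. Then there are a union $R$ of at most $c$ cells of $\cC_c$ and sets $X_1,X_2\subseteq X$, not necessarily disjoint, such that $\lambda(X_1),\lambda(X_2)\geq1/4$ and no component of $G'-(B_\theta(\lambda)\cup R)$ contains both a neighbour of a vertex of $X_1$ and a neighbour of a vertex of $X_2$.
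\end{lemma}

\begin{proof}
We set
$$\ell=4t+2,\qquad e=3(t+2),\qquad \eta=\frac1{100\ell},\qquad \varepsilon=\frac{\eta^{e^2}}{e^2},\qquad \theta=\frac{\varepsilon}{4\ell}.$$
Let $m=m(\varepsilon/\ell^2)$ be given by the cell system, and let $\kappa=m/\theta$. A path is {\em short} if it has at most $\ell$ vertices.

Call the vertices of $G'-B_\theta(\lambda)$ {\em real}. For each $x\in X$, add to this graph $\lceil1/\theta\rceil$ new vertices, the {\em copies} of $x$, each adjacent to exactly the real neighbours of $x$. Let $G^*$ be the resulting graph and let $Y$ be the set of copies. Sharing $\lambda(x)$ equally among the copies of $x$ gives a measure $\mu$ on $Y$ with
\begin{equation}\label{e-light}
\mu(N_{G^*}[v])\leq\theta\quad\text{for every } v\in V(G^*).
\end{equation}
As $X$ is independent, $G^*$ arises from $G'$ by adding non-adjacent twins and deleting vertices. Neither $S_t$ nor $T_t$ has two vertices with the same neighbourhood, so $G^*$ is $(S_t,T_t)$-free. Note that cells contain no copies.

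\subparagraph*{Step 1. A game.}
A {\em routing} $f$ assigns, to some of the pairs $(y,y')\in Y^2$, a short path from $y$ to $y'$ in $G^*$. Let $|f|$ be the $(\mu\times\mu)$-measure of the routed pairs, and let $f(W)$ be the measure of the routed pairs whose path meets a set $W$. One player chooses a routing $f$. The other chooses $C\in\cC_m\cup\{\emptyset\}$ and $Z\subseteq Y$, and pays the first player
$$|f|-\kappa f(C)-\kappa f(Z)+\kappa\mu(Z).$$
We claim that the value of this game is at most $\eta$.

Suppose not. Then some random routing earns more than $\eta$ in expectation against every $(C,Z)$. Let $\nu(P)$ be the probability that it assigns the path $P$ to a $(\mu\times\mu)$-random pair. The total mass $|\nu|$ is at most $1$. Playing $(\emptyset,\emptyset)$, $(C,\emptyset)$ and $(\emptyset,Z)$ shows that
\begin{equation}\label{e-flow}
|\nu|>\eta,\qquad \nu(P\text{ meets }C)\leq1/\kappa,\qquad \nu(P\text{ meets }Z)\leq1/\kappa+\mu(Z)
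\end{equation}
for all $C\in\cC_m$ and $Z\subseteq Y$.

We show that the touching pairs $(P,P')$ have $(\nu\times\nu)$-mass at most $2\varepsilon$. For fixed $P$, apply~\eqref{e-light} and~\eqref{e-flow} with $Z=N_{G^*}[P]\cap Y$. The paths $P'$ containing a copy that touches $P$ have mass at most $(\ell+1)\theta\leq\varepsilon/2$. By symmetry, the pairs that touch by means of a copy have mass at most $\varepsilon$. Now suppose that the pairs whose real vertices touch have mass at least $\varepsilon$. For a real vertex $v$, let $w(v)=\nu(P\text{ contains }v)$, and let $w_0=\sum_vw(v)$. Then $\varepsilon\leq w_0^2$ and $w_0\leq\ell$, and the measure $w/w_0$ is $(\varepsilon/\ell^2)$-dense. So some $C\in\cC_m$ has $w(C)\geq w_0/m\geq\varepsilon/m$. This gives $\nu(P\text{ meets }C)\geq\varepsilon/(m\ell)>1/\kappa$, contradicting~\eqref{e-flow}.

Consider the tree $S_{t+2}$, which has $e$ edges, and direct its edges from one partition class to the other. For every vertex $a$ of the tree, sample $y_a$ from $\mu$. For every edge $ab$, sample a routing and let $P_{ab}$ be the path that it assigns to $(y_a,y_b)$, if any. All samples are independent. Let $\rho(y,y')$ be the probability that $(y,y')$ is routed. As the tree is a subgraph of $K_{e,e}$, two applications of Jensen's inequality show that all the paths $P_{ab}$ exist with probability at least
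$$\mathbb{E}\prod_{i,j\leq e}\rho(y_i,y'_j)\;\geq\;\Bigl(\mathbb{E}_y\bigl(\mathbb{E}_{y'}\rho(y,y')\bigr)^e\Bigr)^e\;\geq\;|\nu|^{e^2}\;>\;e^2\varepsilon.$$
For two vertex-disjoint edges, the probability that both paths exist and touch is at most $2\varepsilon$. There are fewer than $e^2/2$ such pairs. Hence, in some outcome, all the paths exist and vertex-disjoint edges receive anti-complete paths.

Let $P^i_1,\ldots,P^i_{t+2}$ be the paths along the $i$th leg, starting from the centre. Put $A=P^1_1\cup P^2_1\cup P^3_1$ and $D_i=P^i_2\cup\cdots\cup P^i_{t+2}$. These four sets are connected, and $D_1,D_2,D_3$ are pairwise anti-complete. The set $A$ touches $P^i_2$, but no $P^i_k$ with $k\geq3$. Moreover, $P^i_k$ touches $P^i_{k'}$ only if $|k-k'|\leq1$. So a shortest path in $D_i$ from $P^i_{t+2}$ to $N_{G^*}[A]$ has at least $t+1$ vertices, and its last $t+1$ vertices form a tail of $A$. This contradicts Lemma~\ref{l-tails} and proves the claim.

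\subparagraph*{Step 2. Moving the copies far apart.}
By Step~1, there is a random pair $(C,Z)$ that pays at most $\eta$ in expectation against every routing. The empty routing gives $\kappa\,\mathbb{E}\mu(Z)\leq\eta$. Let $Z_0$ be the set of copies that lie in $Z$ with probability at least $1/(4\kappa\ell)$. Then $\mu(Z_0)\leq4\ell\eta=0.04$. By Lemma~\ref{l-round}, a union $R_1$ of a constant number of cells of $\cC_m$ meets every short path that meets $C$ with probability at least $1/(4\kappa)$.

Let $G^{**}=G^*-(Z_0\cup R_1)$. Call two vertices {\em close} if a short path joins them in $G^{**}$, and let $f$ route every close pair of copies along such a path. Each of these paths meets $C$ with probability at most $1/(4\kappa)$, and likewise for $Z$. So $f$ earns at least $|f|/2$ in expectation. Hence the close pairs have $(\mu\times\mu)$-measure at most $2\eta$.

\subparagraph*{Step 3. Cutting between layers.}
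Choose a root in each component of $G^{**}$ and divide the component into layers according to the distance from its root. List all the layers, one component after another. Suppose that the cumulative $\mu$-measure first reaches $0.4$ at layer $j$ of a component $D$. Let the {\em window} $W$ consist of layers $j,\ldots,j+t$ of $D$.

Among any three vertices of $W$, some two are close. If $j\leq t$, this holds because all of them are within distance $2t$ of the root. If $j>t$, take shortest paths from the three vertices to the root, and keep their parts in layers $j-t,\ldots,j$. These parts are tails of the union of the earlier layers of $D$. By Lemma~\ref{l-tails}, two of them touch, so two of our vertices are at distance at most $4t+1$. Taking three samples from $\mu$, we deduce that $\mu(W)^3\leq3\cdot2\eta\cdot\mu(W)$, and so $\mu(W)<0.1$.

Let $Y_1$ and $Y_2$ be the sets of copies in the layers listed before and after the window, respectively. Then $0.3\leq\mu(Y_1)<0.4$ and $\mu(Y_2)\geq0.96-0.4-0.1>1/4$. Let $X_i$ be the set of vertices of $X$ with a copy in $Y_i$.

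Let $\cQ$ consist of the induced paths on $t+1$ real vertices of $D$ that start in layer $j$ and otherwise lie in later layers. If $j=0$, they all contain the root. If $j>0$, they are tails of the union of the earlier layers of $D$. So no three are pairwise anti-complete, and Lemma~\ref{l-hit}(i) gives a union $R_2$ of cells that meets them all. Put $R=R_1\cup R_2$.

Suppose that some component of $G'-(B_\theta(\lambda)\cup R)$ contains neighbours of both $X_1$ and $X_2$. Then $G^{**}-R_2$ has an induced path from $Y_1$ to $Y_2$ whose internal vertices are real. This path lies in $D$ and crosses the window. Its last vertex in layer $j$ and the next $t$ vertices form a member of $\cQ$ that misses $R_2$, a contradiction.
\end{proof}

We fix this value of $\theta$ and write $B(\lambda)$ for $B_\theta(\lambda)$. A pair of vertices $x,x'\in U$, possibly equal, is {\em $m$-split} if there is an $m$-simple set $M$, called a {\em witness}, such that no component of $G'-M$ meets both $N[x]$ and $N[x']$. Let $\cD_m$ consist of the singletons of $U$ and the sets $N(x)\cap N(x')$ for the $m$-split pairs $x,x'$. This is our second cell system. Its cells need not be pure.

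\begin{lemma}\label{l-split}
The families $\cD_m$ form a cell system on $U$.
\end{lemma}

\begin{proof}
We first make an observation. Let $\lambda$ be a measure whose support $X\subseteq U$ is independent, and suppose that $B(\lambda)$ lies in a $c$-simple set $M$ for a constant $c$. Then $X$ contains a $c'$-split pair for a constant $c'$. Indeed, apply Lemma~\ref{l-sep} to the pure cells and choose $x\in X_1$ and $x'\in X_2$. The set $M\cup R\cup\{x,x'\}$ is a witness.

Let $\nu$ be an $\varepsilon$-dense measure on $U$. We may assume that every vertex has measure less than $\varepsilon/2$. By Lemma~\ref{l-cluster}(ii) and $q$-colourability, there are a constant $\delta>0$ and an independent set $I\subseteq U$ with $\nu(I)\geq\delta$ such that $\nu(N(x)\cap N(x'))\geq\varepsilon/8$ for all $x,x'\in I$. Let $\lambda$ be $\nu$ conditioned on $I$. Let $c_1$ be the constant of Lemma~\ref{l-hit}(ii) for the pure cells, and let $m_1$ be the constant of Lemma~\ref{l-cluster} for $\theta\delta$.

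\subparagraph*{Case 1.} {\em Every measure on $B(\lambda)$ gives measure at least $1/(qm_1c_1)$ to some pure $c_1$-cell.}\\
By Lemma~\ref{l-round}, the set $B(\lambda)$ lies in a $c$-simple set for a constant $c$. The observation gives a split pair in $I$, whose common neighbourhood has $\nu$-measure at least $\varepsilon/8$.

\subparagraph*{Case 2.} {\em Some measure $\beta$ on $B(\lambda)$ gives measure less than $1/(qm_1c_1)$ to every pure $c_1$-cell.}\\
Every $v\in B(\lambda)$ has $\nu(N(v))\geq\theta\delta$. By Lemma~\ref{l-cluster}(i) and $q$-colourability, there is an independent set $I'\subseteq U$ with $\beta(I')\geq1/(qm_1)$ such that $\nu(N(x)\cap N(x'))\geq\theta\delta/2$ for all $x,x'\in I'$. Let $\lambda'$ be $\beta$ conditioned on $I'$. Every pure $c_1$-cell has $\lambda'$-measure less than $1/c_1$. So, by Lemma~\ref{l-hit}(ii), the set $B(\lambda')$ lies in a $c_1$-simple set. The observation gives a split pair in $I'$, whose common neighbourhood has $\nu$-measure at least $\theta\delta/2$.
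\end{proof}

Our auxiliary regions will be components of $G'-(N[\Pi]\cup\Sigma)$ for small sets $\Pi$ and $\Sigma$. The final lemma lets us keep these sets small.

\begin{lemma}\label{l-forget}
There are constants $b$ and $r$ with the following property. Let $\Pi,\Sigma\subseteq U$ with $|\Pi|+|\Sigma|=r$. Then there is a family $\cN$ of at most $2b$ cells of $\cD_b$ such that for every $v\in U\setminus(N[\Pi]\cup\Sigma\cup\bigcup\cN)$ there are $\Pi^-\subseteq\Pi$ and $\Sigma^-\subseteq\Sigma$ for which
\begin{itemize}
\item $|\Pi^-|+|\Sigma^-|\leq r-2b-1$, and
\item the component of $G'-(N[\Pi^-]\cup\Sigma^-\cup\bigcup\cN)$ containing $v$ is disjoint from $N[\Pi]\cup\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $b$ at least as large as the constants of Lemmas~\ref{l-hit}(ii) and~\ref{l-sep} for $(\cD_m)$, and as the bound on the size of a $\theta$-net for neighbourhoods. Let $r=32qb^2$. One of $\Pi$ and $\Sigma$ contains an independent set $X$ of size $16b^2$. Let $\lambda$ be uniform on $X$, and take $R,X_1,X_2$ from Lemma~\ref{l-sep}, applied to $(\cD_m)$. Then $|X_1|,|X_2|\geq4b^2\geq3b+1$.

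Suppose that $v\in U\setminus(X\cup B(\lambda)\cup R)$, and let $C_v$ be its component in $G'-(B(\lambda)\cup R)$. For some $i=i(v)$, no vertex of $X_i$ has a neighbour in $C_v$. As $C_v$ is connected and contains $v\notin X$, it follows that $C_v\cap N[X_i]=\emptyset$.

First suppose that $X\subseteq\Pi$. A $\theta$-net $X_0\subseteq X$ has size at most $b$ and satisfies $B(\lambda)\subseteq N[X_0]$. Let $\cN$ consist of the cells that form $R$. Given $v$, remove $X_{i(v)}\setminus X_0$ from $\Pi$. The resulting component of $v$ lies in $C_v$, so it has the required property.

Now suppose that $X\subseteq\Sigma$. If some cell of $\cD_b$ contains at least $|X|/b=16b$ vertices of $X$, then we let $\cN$ consist of this cell and remove these vertices from $\Sigma$. Otherwise, by Lemma~\ref{l-hit}(ii), at most $2b$ cells of $\cD_b$ cover $B(\lambda)\cup R$. Let $\cN$ consist of these cells. Given $v$, remove $X_{i(v)}$ from $\Sigma$. Again the resulting component of $v$ lies in $C_v$.
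\end{proof}

A {\em $c$-piece} is a pair $(M,A)$, where $M$ is $c$-simple and $A$ is a component of $G-M$. No $c$-piece has rank at most $0$. For $i\geq1$, a $c$-piece $(M,A)$ has {\em rank at most $i$} if there is a $c$-simple set $M^+\supseteq M$ with the following property: every component of $G[A]-M^+$ is contained in $A'$ for some $c$-piece $(M',A')$ of rank at most $i-1$. We stress that $A'$ need not be a subset of $A$. By induction, a piece of rank at most $i$ also has rank at most $i+1$. We can now prove the main result of this section.

\begin{theorem}\label{t-dec}
There is a constant $c=c(q,s,t)$ such that the $c$-piece $(\emptyset,V(G))$ has rank at most $n+1$.
\end{theorem}

\begin{proof}
Let $b$ and $r$ be as in Lemma~\ref{l-forget}, and put $c=c_0+b(r+2b+1)$. A {\em position} consists of
\begin{itemize}
\item sets $\Pi,\Sigma\subseteq U$ with $|\Pi|+|\Sigma|\leq r$,
\item a $b$-simple set $M_x$ for each $x\in\Pi$, and
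\item a component $A$ of $G-M$, where $M=M_0\cup\Sigma\cup\bigcup_{x\in\Pi}M_x$,
\end{itemize}
such that, for every $x\in\Pi$, the component of $G'-M_x$ containing $A$ is disjoint from $N[x]$. In particular, $A$ lies in a component $\Omega$ of $G'-(N[\Pi]\cup\Sigma)$, which we call the {\em region} of the position. We prove by induction on $|\Omega|$ that the $c$-piece $(M,A)$ has rank at most $|\Omega|$.

If $|\Pi|+|\Sigma|=r$, then take $\cN$ from Lemma~\ref{l-forget}. Otherwise let $\cN=\emptyset$. Each cell of $\cN$ is a singleton or comes from a $b$-split pair; in the latter case we fix the pair and a witness. Choose any $a\in A$. Let $M^+$ be the union of $M$, $\{a\}$, the singletons of $\cN$ and the witnesses. This set is $c$-simple.

Let $A^-$ be a component of $G[A]-M^+$, and let $v\in A^-$. For each of the fixed pairs, the component of $v$ in $G'$ minus the witness is disjoint from $N[x]$ for at least one vertex $x$ of the pair. We {\em select} such a vertex $x$. The cell of the pair lies in $N[x]$, so $v\notin\bigcup\cN$.

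If $|\Pi|+|\Sigma|=r$, then take $\Pi^-$ and $\Sigma^-$ from Lemma~\ref{l-forget} for $v$. Otherwise put $\Pi^-=\Pi$ and $\Sigma^-=\Sigma$. Let $\Pi'$ consist of $\Pi^-$ and the selected vertices. Vertices of $\Pi^-$ keep their sets $M_x$, and each other vertex of $\Pi'$ receives a witness for which it was selected. Let $\Sigma'$ consist of $\Sigma^-$, the vertex $a$ and the singletons of $\cN$. In both cases $|\Pi'|+|\Sigma'|\leq r$.

The set $M'=M_0\cup\Sigma'\cup\bigcup_{x\in\Pi'}M_x$ is contained in $M^+$, so $A^-$ lies in a component $A'$ of $G-M'$. For every $x\in\Pi'$, the component of $G'-M_x$ containing $A'$ is the one containing $v$, and so it is disjoint from $N[x]$. Hence we have a new position.

Its region $\Omega'$ is connected, contains $v$ and avoids $N[\Pi^-]\cup\Sigma^-\cup\bigcup\cN$. By the choice of $\Pi^-$ and $\Sigma^-$, it avoids $N[\Pi]\cup\Sigma$. It also avoids $a$. Therefore $\Omega'\subseteq\Omega\setminus\{a\}$, and by induction $(M',A')$ has rank at most $|\Omega|-1$. This holds for every $A^-$, so $(M,A)$ has rank at most $|\Omega|$.

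Finally, every component $A$ of $G-M_0$ gives a position with $\Pi=\Sigma=\emptyset$, so $(M_0,A)$ has rank at most $n$. Taking $M^+=M_0$ shows that $(\emptyset,V(G))$ has rank at most $n+1$.
\end{proof}

\section{Odd Cycle Transversal}\label{s-oct}

In this section we deduce Theorems~\ref{t-oct} and~\ref{t-hom} from a single algorithm. Here $J$ may have loops. An instance of {\sc Weighted $J$-Colouring} is {\em rigid} if there are no two distinct colours $a,a'$ in one list and two distinct colours $b,b'$ in one list such that $ab$, $ab'$, $a'b$ and $a'b'$ are all edges of $J$.

\begin{lemma}\label{l-alg}
Fix $J$, $q$ and $t$. Rigid instances of {\sc Weighted $J$-Colouring} can be solved in polynomial time for $q$-colourable $(tS_t,tT_t)$-free graphs.
\end{lemma}

\begin{proof}
We may assume that $q,t\geq2$ and that $G$ is connected. Fix orders on $V(G)$ and $V(J)$. Of two colourings of the same set, the {\em better} one is the one of lower cost, with ties broken lexicographically. Let $c=c(q,2,t)$ be as in Theorem~\ref{t-dec}.

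A {\em guess} is a colouring $\psi$ of a union of at most $c$ $c$-cells such that, within each of these cells, vertices with equal lists have equal colours. There are $n^{O(c)}$ cells and a constant number of possible lists, so we can enumerate all guesses in polynomial time. A {\em subproblem} is a pair $(\psi,A)$, where $\psi$ is a guess with domain $M$ and $A$ is a component of $G-M$. A {\em solution} to it is a colouring of $A$ that respects the lists and, together with $\psi$, maps every edge with an end in $A$ to an edge of $J$. Its cost is the total cost of these edges and of the vertices of $A$.

We store at most one solution for each subproblem; initially we store none. To {\em try} a colouring for a subproblem is to store it if it is a solution and is better than the stored one, if any. We perform $n+1$ rounds, each with two phases.
\begin{enumerate}
\item {\em Restriction.} For every subproblem $(\psi,A)$ and every stored colouring whose domain contains $A$, try the restriction of this colouring to $A$.
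\item {\em Assembly.} For every subproblem $(\psi,A)$ and every guess $\psi^+$ that extends $\psi$, consider all subproblems $(\psi^+,A^-)$ with $A^-\subseteq A$. If each has a stored solution, then try the colouring of $A$ formed by these solutions and $\psi^+$.
\end{enumerate}
We return the solution stored for $(\emptyset,V(G))$, or report that there is none. This takes polynomial time, and anything returned is a solution of the instance.

Suppose that the instance has a solution, and let $\varphi$ be the best one. Declare a set pure if any two of its vertices with equal lists have equal colours under $\varphi$. Then (P1) holds. A set that is not pure contains two vertices with the same list and different colours. By rigidity, their common neighbourhood is pure. So (P2) holds with $s=2$.

If $M$ is $c$-simple, then $\varphi|_M$ is a guess. Moreover, for every component $A$ of $G-M$, the best solution to $(\varphi|_M,A)$ is $\varphi|_A$, since substituting a better one into $\varphi$ would improve $\varphi$. So once $\varphi|_A$ has been tried for this subproblem, it stays stored.

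We claim that this has happened after round $i$ for every $c$-piece $(M,A)$ of rank at most $i$. Take $M^+$ from the definition of rank, and let $A^-$ be a component of $G[A]-M^+$. As $M\subseteq M^+$, it is a component of $G-M^+$. By induction, $\varphi|_{A'}$ is stored after round $i-1$ for some $A'\supseteq A^-$. So the restriction phase of round $i$ tries $\varphi|_{A^-}$ for $(\varphi|_{M^+},A^-)$. The assembly phase then tries $\varphi|_A$ for $(\varphi|_M,A)$. This proves the claim. By Theorem~\ref{t-dec}, the algorithm returns $\varphi$.
\end{proof}

Scott~\cite{Sc} proved that, for every tree $F$ and every $\omega$, the graphs with clique number at most $\omega$ and no induced subdivision of $F$ have bounded chromatic number. If $F$ contains an induced $tS_t$, then so does every subdivision of $F$. This gives the following.

\begin{lemma}[\cite{Sc}]\label{l-scott}
For all $t$ and $\omega$ there is a $q$ such that every $tS_t$-free graph with clique number at most $\omega$ is $q$-colourable.
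\end{lemma}

We also need a result of Okrasa, Piecyk and Rz\k{a}\.zewski, in the form used in~\cite{OR21}.

\begin{lemma}[\cite{OPR}]\label{l-factors}
Every graph $J$ has a finite family of {\em factors}, which are graphs with loops allowed, with the following property. If {\sc List $J'$-Colouring} is polynomial-time solvable for a hereditary class for every factor $J'$, then so is {\sc List $J$-Colouring}.
\end{lemma}

Two colours are {\em incomparable} if neither neighbourhood contains the other. A {\em predator} consists of incomparable colours $a,a'$ and incomparable colours $b,b'$ such that $ab$, $ab'$, $a'b$ and $a'b'$ are edges. A graph is {\em non-predacious}~\cite{OR21} if each of its factors has no predator or is a bi-arc graph. About bi-arc graphs $J'$ we only need to know that {\sc List $J'$-Colouring} is polynomial-time solvable for all graphs~\cite{FHH}.

\begin{proof}[Proof of Theorem~\ref{t-hom}]
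As $J$ has no loops, we may reject $G$ if it has a larger clique than $J$. For some fixed $t$, the remaining graphs are $(tS_t,tT_t)$-free; if $J$ is triangle-free, this uses the fact that $T_t$ contains a triangle. They form a hereditary class, which has bounded chromatic number by Lemma~\ref{l-scott}. In~(i), every instance is rigid, so Lemma~\ref{l-alg} applies.

For~(ii), by Lemma~\ref{l-factors} it suffices to solve {\sc List $J'$-Colouring} for this class when $J'$ has no predator. While some list contains distinct colours $a,a'$ with $N_{J'}(a)\subseteq N_{J'}(a')$, we may delete $a$ from that list. Afterwards the instance is rigid, and Lemma~\ref{l-alg} applies.
\end{proof}

For hardness we use the following construction. Given a finite set $\cF$, let $h\geq2$ be an upper bound on the number of vertices of its members. For a graph $F$ of maximum degree at most $3$, let $F^h$ be obtained by subdividing every edge $2h$ times. Every subgraph of $F^h$ with at most $h$ vertices, or with at most $h$ edges, belongs to $\cS$. So $F^h$ is $\cF$-free if $\cF\cap\cS=\emptyset$, and the line graph of $F^h$ is $\cF$-free if $\cF\cap\cT=\emptyset$.

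\begin{proof}[Proof of Theorem~\ref{t-oct}]
The independent odd cycle transversals of $G$ are exactly the sets that can receive colour $3$ in a $3$-colouring. So the algorithm is Theorem~\ref{t-hom}(i) with $J=K_3$, where giving colour $3$ to a vertex costs its weight and all other costs are zero.

Now suppose that $\cF\cap\cS=\emptyset$. For graphs $F$ of maximum degree at most $3$, it is \NP-hard to find the least number $k$ of edges whose deletion makes $F$ bipartite~\cite{Ya}. Choosing one subdivision vertex on each of $k$ such edges gives an independent odd cycle transversal of $F^h$. Conversely, let $S$ be an odd cycle transversal of $F^h$. Extend a $2$-colouring of $F^h-S$ to $S$, one vertex at a time, creating at most one monochromatic edge per vertex. Every edge of $F$ whose ends have equal colours corresponds to a path of odd length in $F^h$, which must contain a monochromatic edge. Hence $k\leq|S|$. So a minimum independent odd cycle transversal of $F^h$ has size $k$.
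\end{proof}

\section{Feedback Vertex Set}\label{s-fvs}

In this section we prove Theorem~\ref{t-sparse}, which includes the case where $\cX$ is the class of forests. Membership of $\cX$ is a global condition, so we must store several solutions for each subproblem. A {\em boundaried graph} is a graph with an ordered set of boundary vertices. We {\em glue} two boundaried graphs with boundaries of equal size by identifying corresponding boundary vertices. We use the following standard form of Courcelle's theorem.

\begin{lemma}[\cite{Bo,Co}]\label{l-types}
Let $\cX$ be a definable class and let $p$ and $w$ be fixed. The boundaried graphs with at most $p$ boundary vertices, no two of which are adjacent, can be divided into finitely many {\em types} such that:
\begin{itemize}
\item[(i)] if two graphs of the same type are each glued to the same boundaried graph, then both results or neither belong to $\cX$;
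\item[(ii)] in polynomial time we can compute the type of a boundaried graph or find that its treewidth exceeds $w$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{l-alg2}
For every $t$ and every sparse definable class $\cX$, weighted {\sc Independent $\cX$-Transversal} is polynomial-time solvable for $(tS_t,tT_t)$-free graphs.
\end{lemma}

\begin{proof}
Choose $s\geq2$ such that no graph in $\cX$ has a $K_{s,s}$ subgraph, and assume that $t\geq2$. The $(tS_t,tT_t)$-free graphs in $\cX$ are $(K_{2s},K_{s,s})$-free. By the theorem of Lozin and Razgon quoted in Section~\ref{s-intro}, their treewidth is at most a constant $w$. So an input graph $G$ that has a solution is $(w+2)$-colourable. Let $c=c(w+2,s,t)$, and use the types of Lemma~\ref{l-types} with $p=cs$. We compare vertex sets by weight, breaking ties lexicographically by their characteristic vectors. We do not assume that $G$ is connected.

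\subparagraph*{The algorithm.}
A {\em guess} is a pair $(M,D)$, where $M$ is a union of at most $c$ $c$-cells of a single component of $G$, and $D\subseteq M$ has size at most $cs$. Let $A$ be a union of components of $G-M$. A {\em partial solution} for $(M,D,A)$ is an independent set $Z\subseteq A$ with no neighbour in $M\setminus D$. Its {\em remainder} is the graph $G[(A\setminus Z)\cup D]$ without the edges inside $D$, with boundary $D$ ordered as in $V(G)$. We discard a partial solution if Lemma~\ref{l-types}(ii) reports that its remainder has treewidth greater than $w$. Otherwise its {\em type} is that of its remainder.

A {\em subproblem} is a triple $(M,D,A)$ in which $A$ is a single component of $G-M$. For every subproblem and every type, we store the best partial solution of that type tried so far.

To {\em combine} subproblems $(M,D,A_1),\ldots,(M,D,A_k)$, we start with the empty set and proceed for $j=1,\ldots,k$. We form every union of a set kept at the previous step with a set stored for $(M,D,A_j)$. These unions are partial solutions for $(M,D,A_1\cup\cdots\cup A_j)$, and we keep the best one of each type. This takes polynomial time and yields a constant number of sets.

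We perform $n+1$ rounds, each with two phases.
\begin{enumerate}
\item {\em Restriction.} For every subproblem $(M,D,A)$ and every stored set $Z$, try $Z\cap A$.
\item {\em Assembly.} For every subproblem $(M,D,A)$ and every guess $(M^+,D^+)$ with $M\subseteq M^+$, combine all subproblems $(M^+,D^+,A^-)$ with $A^-\subseteq A$. For each resulting set $Z$, try $Z\cup((M^+\setminus D^+)\cap A)$ for $(M,D,A)$.
\end{enumerate}
Finally, we combine the subproblems $(\emptyset,\emptyset,A)$ over all components $A$ of $G$. We return the best resulting set whose remainder belongs to $\cX$, if there is one. By Lemma~\ref{l-types}(i), this membership depends only on the type. The running time is polynomial, and anything returned is a solution.

\subparagraph*{Correctness.}
Suppose that a solution exists, and let $S$ be the best one. Let $(M,D)$ be a guess with $D=M\setminus S$, and let $A$ be a union of components of $G-M$. Then $S\cap A$ is a partial solution for $(M,D,A)$. Its remainder is a subgraph of $G-S$, so it is not discarded. We claim that
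\begin{equation}\label{e-best}
S\cap A\text{ is the best partial solution of its type for }(M,D,A).
\end{equation}
Indeed, let $Z$ be a better one, and put $S'=(S\setminus A)\cup Z$. Every neighbour of $A$ outside $A$ lies in $M$, so $S'$ is independent. The graphs $G-S$ and $G-S'$ are obtained by gluing $G-(S\cup A)$ along $D$ to the remainders of $S\cap A$ and $Z$, respectively. By Lemma~\ref{l-types}(i), $G-S'\in\cX$. This contradicts the choice of $S$.

By~\eqref{e-best}, once $S\cap A$ is stored for such a subproblem, it stays stored. Also, if $S\cap A_j$ is stored for $(M,D,A_j)$ for all $j$, then combining these subproblems keeps $S\cap(A_1\cup\cdots\cup A_j)$ at step $j$.

Consider a component $G_0$ of $G$. Declare a subset of $V(G_0)$ pure if it has fewer than $s$ vertices outside $S$. Then (P1) holds. Any $s$ vertices outside $S$ have fewer than $s$ common neighbours outside $S$, so (P2) holds. If $M$ is $c$-simple in $G_0$, then $(M,M\setminus S)$ is a guess.

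We show that if a $c$-piece $(M,A)$ of $G_0$ has rank at most $i$, then $S\cap A$ is stored for $(M,M\setminus S,A)$ after round $i$. Take $M^+$ from the definition of rank. For every component $A^-$ of $G[A]-M^+$, by induction $S\cap A'$ is stored after round $i-1$ for some $A'\supseteq A^-$. So the restriction phase of round $i$ stores $S\cap A^-$ for $(M^+,M^+\setminus S,A^-)$. Combining these subproblems yields $(S\cap A)\setminus M^+$, and so the assembly phase tries $S\cap A$.

By Theorem~\ref{t-dec}, after $n+1$ rounds $S\cap V(G_0)$ is stored for $(\emptyset,\emptyset,V(G_0))$. This holds for every component $G_0$, so the algorithm returns $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-sparse}]
If $\cF$ contains a graph from $\cS$ and a graph from $\cT$, then the $\cF$-free graphs are $(tS_t,tT_t)$-free for some $t$, and we apply Lemma~\ref{l-alg2}.

For graphs $F$ of maximum degree at most $3$, it is \NP-hard to find the least number of vertices~\cite{FFGMS}, or of edges~\cite{FFM}, whose deletion makes $F$ planar. We use the graph $F^h$ from Section~\ref{s-oct}.

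First suppose that $\cF\cap\cS=\emptyset$. In a vertex set whose deletion makes $F^h$ planar, any subdivision vertex can be replaced by an end of the corresponding edge of $F$. The vertices of $F$ are independent in $F^h$. So the optimum for $F^h$ equals the vertex deletion number of $F$.

Now suppose that $\cF\cap\cT=\emptyset$, and consider the line graph of $F^h$. Deleting its vertices corresponds to deleting edges of $F^h$, and a graph of maximum degree at most $3$ is planar if and only if its line graph is planar~\cite{Se}. We may always delete the middle edges of the subdivided edges, and these are independent in the line graph. So the optimum equals the edge deletion number of $F$.
\end{proof}

\section{Conclusions}\label{s-con}

We have classified {\sc Independent Feedback Vertex Set} and {\sc Independent Odd Cycle Transversal} for $H$-free graphs. We have also determined the finite sets $\cF$ for which every sparse definable independent transversal problem is tractable for $\cF$-free graphs. The price of independence does not govern this behaviour. For odd cycle transversals of $P_6$-free graphs the price is unbounded~\cite{DJPPZ}, yet requiring independence turns an \NP-hard problem into a polynomial-time solvable one.

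For an individual problem, the condition in Theorem~\ref{t-sparse} need not be necessary, and our results do not settle the following.

\begin{openproblem}
Determine the complexity of {\sc Independent Feedback Vertex Set} and {\sc Independent Odd Cycle Transversal} for $\cF$-free graphs for the remaining finite sets $\cF$.
\end{openproblem}

Our subproblems overlap, and we rely on the uniqueness of a best solution to make their answers agree. The method therefore does not count solutions.

\begin{openproblem}
Can the independent feedback vertex sets and the independent odd cycle transversals of a $(tS_t,tT_t)$-free graph be counted in polynomial time?
\end{openproblem}

Finally, the degrees of our polynomials grow very quickly with $t$, and we have not tried to optimise them.

\begin{openproblem}
Can the two problems of Theorem~\ref{t-H} be solved in time $n^{O(t)}$ for $P_t$-free graphs?
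\end{openproblem}

\end{document}
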